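\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=28mm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{ex}{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\les}{\lesssim}
\newcommand{\less}{\lessapprox}
\newcommand{\eps}{\epsilon}

\title[Pointwise convergence for the periodic Schr\"odinger equation]{Weighted estimates and pointwise convergence for the periodic Schr\"odinger equation}
\author{Claude}
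\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study Carleson's convergence problem for the Schr\"odinger equation on the torus $\T^d$. On the circle, we prove almost everywhere convergence to the initial data in $H^s$ for every $s>5/16$. This improves the condition $s>1/3$ of Moyua and Vega, which is the limit of the Strichartz and decoupling methods. We also show that the largest Hausdorff dimension of a divergence set is $2-4s$ when $1/3\le s\le 1/2$, as conjectured by Eceizabarrena and Luc\`a. For $d\ge2$, we show that the critical regularity is $d/(d+2)$ rather than the conjectured $d/(2(d+1))$, and we find the dimension of the divergence sets. The results on the circle come from a large value estimate, which also gives sharp weighted $L^p$-estimates.
\end{abstract}

\maketitle

\section{Introduction}
This paper deals with weighted estimates for periodic solutions of the free Schr\"odinger equation and with their consequences for pointwise convergence. Let $\T=\R/\Z$ and $e(\theta)=e^{2\pi i\theta}$. For $f\in H^s(\T^d)$, the solution of $2\pi i\partial_tu=\Delta u$ with initial data $f$ is
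\[
\bU f(x,t)=\lim_{j\to\infty}\sum_{|n|\le 2^j}\widehat f(n)\,e(n\cdot x+|n|^2t),
\]
defined wherever the limit exists. We say that $x$ is a point of convergence if $\bU f(x,t)$ is defined for all small $t$ and tends to $\bU f(x,0)$ as $t\to0$. The remaining points form the divergence set $\cD(f)$. We put
\[
D_d(s)=\sup_{f\in H^s(\T^d)}\dim_H\cD(f),\qquad 0<s\le d/2 .
\]
Carleson's problem asks for which $s$ all the sets $\cD(f)$ have measure zero. Its fractal version asks for $D_d(s)$.

On $\R^d$, the critical regularity is $\frac{d}{2(d+1)}$; see \cite{Ca,DK,Bo16,DGL,DZ}. On the circle, Moyua and Vega \cite{MV} proved in 2008 that $s>1/3$ is sufficient and that $s\ge1/4$ is necessary. In higher dimensions, $s>\frac d{d+2}$ is sufficient and $s\ge\frac{d}{2(d+1)}$ is necessary \cite{WZ,CLS}. Eceizabarrena and Luc\`a \cite{EL} extended these results to
\begin{equation}\label{eqn:known}
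\min\Big\{d,\ \frac{d+1}{d}(d-2s)\Big\}\le D_d(s)\le\min\Big\{d,\ \frac{d+2}{d}(d-2s)\Big\},
\end{equation}
and conjectured that the lower bound is the true value. See \cite{MYZ} for the corresponding conjecture on the maximal function. All of these sufficient conditions come from the periodic Strichartz estimates \cite{Bo93,BD}.

For $d=1$, the problem belongs to the weighted theory of the parabola. Suppose that $\widehat f$ is supported on $[-N,N]$. After parabolic rescaling, $\bU f$ has one frequency in each arc of length $N^{-1}$ on the parabola. We have to estimate it against a weight whose mass on each vertical strip is controlled. Kim and Ko \cite{KK} proved weighted square function and wave envelope estimates for general functions with Fourier support near the parabola, and one of their lower bounds uses an essentially periodic solution from \cite{BBCRV}. Like decoupling, such estimates use only the curvature and the separation of the frequencies. This information cannot give an exponent below $1/3$: Fu, Ren and Wang \cite{FRW} showed that $1/3$ is sharp for the $L^4$ maximal estimate when the squares are replaced by a suitable uniformly convex sequence.

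Our main goal is to go below $1/3$ by using the arithmetic of the squares.

\begin{theorem}\label{thm:circle}
If $s>5/16$ and $f\in H^s(\T)$, then $\bU f(x,t)\to f(x)$ as $t\to0$ for almost every $x$. Moreover, for $5/16<s\le1/2$,
\[
2-4s\le D_1(s)\le\max\{2-4s,\ 6-16s\}.
\]
In particular, $D_1(s)=2-4s$ for $1/3\le s\le1/2$.
\end{theorem}

The circle turns out to be exceptional. In every other dimension, it is the upper bound in \eqref{eqn:known} that is sharp.

\begin{theorem}\label{thm:torus}
Let $d\ge2$. For every $0<s<\frac d{d+2}$ there is $f\in H^s(\T^d)$ such that
\[
\limsup_{t\to0}|\bU f(x,t)|=\infty\quad\text{for almost every }x.
\]
Moreover, $D_d(s)=\min\{d,\frac{d+2}{d}(d-2s)\}$ for all $0<s\le d/2$.
\end{theorem}

\begin{remark}
Theorem \ref{thm:torus} settles Carleson's problem for $d\ge2$ except at the endpoint $s=\frac d{d+2}$. On the circle we do not reach the conjectured exponent, and almost everywhere convergence is left open for $1/4\le s\le5/16$. Our comparisons are with the literature known to us. The example behind Theorem \ref{thm:torus} is short, and we claim no priority for it in case it has been observed elsewhere.
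\end{remark}

We next state the weighted estimate. For a trigonometric polynomial $f$, let
\[
\bU^*f(x)=\sup_{t\in\T}|\bU f(x,t)| .
\]
We write $A\less B$ if $A\le C_\eps N^\eps B$ for every $\eps>0$.

\begin{theorem}\label{thm:weighted}
Let $0<\alpha\le1$, $1\le p<\infty$ and $N\ge2$. Let $\nu$ be a Borel measure on $\T$ such that $\nu(I)\le|I|^\alpha$ for every arc $I$ with $|I|\ge1/N$. If $\widehat f$ is supported on $[-N,N]$, then
\begin{equation}\label{eqn:weighted}
\|\bU^*f\|_{L^p(\nu)}\less N^{\zeta}\|f\|_2,\qquad
\zeta=\max\Big\{\frac12-\frac\alpha p,\ \frac{2-\alpha}4,\ \frac{6-\alpha}{16}\Big\}.
\end{equation}
\end{theorem}

The same bound then holds for $\|\bU f\|_{L^p(\mu)}$, where $\mu$ is any measure on $\T\times\T$ with $\mu(I\times\T)\le|I|^\alpha$ for these arcs. The first two exponents in \eqref{eqn:weighted} are forced by familiar examples.

\begin{ex}[A single peak]\label{ex:peak}
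If $\widehat f=1$ on $[-N,N]$, then $\bU^*f(x)\gtrsim N^{1/2}\|f\|_2$ for $|x|\le\frac1{10N}$. Placing mass $N^{-\alpha}$ on this arc shows that $\zeta\ge\frac12-\frac\alpha p$ is necessary.
\end{ex}

\begin{ex}[Arithmetic progressions]\label{ex:AP}
Let $q\sim N^{\alpha/2}$ be odd, and let $\widehat f$ be the indicator of $\{|n|\le N:n\equiv1 \bmod q\}$. All the terms of $\bU f$ have the same phase at the points
\[
(x,t)=\Big(\frac jq-\frac{2k}{q^2},\ \frac k{q^2}\Big),\qquad j,k\in\Z .
\]
Hence $\bU^*f\gtrsim(N/q)^{1/2}\|f\|_2$ on the $\frac1{10N}$-neighborhood of $q^{-2}\Z$. A constant multiple of the uniform probability measure on this set is admissible, so $\zeta\ge\frac{2-\alpha}4$ is necessary.
\end{ex}

Thus \eqref{eqn:weighted} is sharp for every $p$ when $\alpha\le2/3$, and for $p\ge\frac{16\alpha}{2+\alpha}$ in general. For Lebesgue measure it is sharp when $p\ge16/3$. The Strichartz estimate gives the sharp bound only for $p\ge6$.

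Theorem \ref{thm:weighted} and the upper bounds in Theorem \ref{thm:circle} follow from a large value estimate.

\begin{theorem}\label{thm:large}
Let $\widehat f$ be supported on $[-N,N]$ with $\|f\|_2=1$, and let $\lambda>0$. If $X\subset\T$ is $N^{-1}$-separated and $\bU^*f\ge\lambda$ on $X$, then
\begin{equation}\label{eqn:large}
\#X\less N^2\lambda^{-4}+N^6\lambda^{-16}.
\end{equation}
\end{theorem}

The conjectured bound is $N^2\lambda^{-4}$, which is attained in Example \ref{ex:AP}. Theorem \ref{thm:large} proves it for $\lambda\ge N^{1/3}$. The closest earlier result is due to Demeter \cite{De}, who proved it when $\lambda$ is within a small fixed power of $N$ of its largest possible size $N^{1/2}$. The Strichartz estimate gives $\#X\less N^3\lambda^{-6}$, which is trivial for $\lambda\le N^{1/3}$.

As in \cite{De}, the proof of Theorem \ref{thm:large} starts from the $TT^*$ argument. This leads to a graph in which two space-time points are adjacent when their difference is close to a rational point $(a/q,b/q)$. We bound the number of edges by counting paths of length two. To each vertex we attach a common divisor of many of its denominators, in the spirit of the GCD graphs of \cite{KM,GW}, and we use these divisors to partition the vertices into classes. The large sieve shows that a vertex rarely has many neighbors in one class. The spacing of Farey fractions shows that the common neighbors of two vertices lie in few classes.

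For Theorem \ref{thm:torus}, we replace the progression in Example \ref{ex:AP} by a rotated lattice. The idea of using vectors that are isotropic modulo a prime is borrowed from restriction theory over finite fields \cite{MT}.

\subsection*{Organization of the paper}
Section \ref{sec:app} derives Theorem \ref{thm:weighted} and the upper bounds for divergence sets, and gives an application to the cubic equation. Theorem \ref{thm:large} is proved in Section \ref{sec:large}. The lower bounds in Theorems \ref{thm:circle} and \ref{thm:torus} are proved in Section \ref{sec:lower}. Appendix \ref{sec:kernel} contains the proof of a standard kernel estimate.

\subsubsection*{Notations}\ \\[3pt]
$\bullet$ $A\les B$ means $A\le CB$, where $C$ may depend on the dimension and on fixed exponents. $A\sim B$ means $A\les B\les A$.\\[3pt]
$\bullet$ $\|\theta\|$ is the distance from $\theta$ to $\Z$, and $\cH^\alpha$ is the $\alpha$-dimensional Hausdorff measure.\\[3pt]
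$\bullet$ $\tau(n)$ is the number of divisors of $n$. We use freely that $\tau(n)\le C_\eps n^\eps$.\\[3pt]
$\bullet$ By the large sieve we mean the following standard inequality and its dual (see \cite{Mo} for $d=1$): if $X\subset\T^d$ is $N^{-1}$-separated and $\widehat g$ is supported on $\{|n|\le N\}$, then $\sum_{x\in X}|g(x)|^2\les N^d\|g\|_2^2$.

\section{Proof of Theorem \ref{thm:weighted} and some applications}\label{sec:app}
In this section we assume Theorem \ref{thm:large}.

\subsection{Large value estimates imply weighted estimates}
Let $\|f\|_2=1$, so that $\bU^*f\le2N^{1/2}$. Apply \eqref{eqn:large} to a maximal $N^{-1}$-separated subset of $\{\bU^*f\ge\lambda\}$. This gives
\begin{equation}\label{eqn:levelnu}
\lambda^p\,\nu\{\bU^*f\ge\lambda\}\less N^{2-\alpha}\lambda^{p-4}+N^{6-\alpha}\lambda^{p-16}.
\end{equation}
Let $\lambda_0=\max\{N^{(2-\alpha)/4},N^{(6-\alpha)/16}\}$. Each term on the right of \eqref{eqn:levelnu} is monotone in $\lambda$. It is $O(\lambda_0^p)$ at $\lambda=\lambda_0$ and $O(N^{p/2-\alpha})$ at $\lambda=2N^{1/2}$. We sum over dyadic $\lambda$ between these values, and use $\nu(\T)\le1$ on the set where $\bU^*f\le\lambda_0$. The result is $\|\bU^*f\|_{L^p(\nu)}^p\less\lambda_0^p+N^{p/2-\alpha}$, which is \eqref{eqn:weighted}. \qed

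\subsection{Upper bounds for divergence sets}
\begin{lemma}\label{lem:dim}
Let $\gamma$ be a continuous function on $(0,d/2]$ with the following property. Whenever $0<s\le d/2$ and $g\ne0$ has frequencies in $\{|n|\le N\}$, an $N^{-1}$-separated set on which $\bU^*g\ge N^s\|g\|_2$ has $\less N^{\gamma(s)}$ points. Then $D_d(s)\le\gamma(s)$.
\end{lemma}

\begin{proof}
Let $f\in H^s$, and let $f_j$ be the part of $f$ with frequencies $2^{j-1}<|n|\le2^j$. For $0<\eta<s/2$, set $E_j=\{\bU^*f_j>2^{-j\eta}\}$. Since $\|f_j\|_2\les2^{-js}$, we have $2^{-j\eta}\ge2^{j(s-2\eta)}\|f_j\|_2$ for large $j$. Hence $E_j$ is covered by $O_\eps(2^{j(\gamma(s-2\eta)+\eps)})$ balls of radius $2^{-j}$, and $\limsup E_j$ has dimension at most $\gamma(s-2\eta)$. For $x$ outside this set, $\sum_j\bU f_j(x,t)$ converges uniformly in $t$. So $\bU f(x,\cdot)$ is continuous and $x\notin\cD(f)$. Now let $\eta\to0$.
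\end{proof}

For $d=1$, Theorem \ref{thm:large} allows us to take $\gamma(s)=\max\{2-4s,6-16s\}$. This is less than $1$ when $s>5/16$. Since $\bU f(x,0)=f(x)$ almost everywhere, we obtain the convergence statement and the upper bound in Theorem \ref{thm:circle}.

For $d\ge2$, we recall the known argument. Bourgain and Demeter \cite{BD} proved that $\|\bU g\|_{L^p(\T^{d+1})}\less\|g\|_2$ for $p=\frac{2(d+2)}d$. By frequency localization, $|\bU g|^p$ is dominated by its convolution with an $L^1$-normalized bump adapted to a box of dimensions $N^{-1}\times\dots\times N^{-1}\times N^{-2}$. Therefore, for any $N^{-1}$-separated set $X$,
\[
\sum_{x\in X}\bU^*g(x)^p\les N^{d+2}\|\bU g\|_p^p\less N^{d+2}\|g\|_2^p .
\]
Lemma \ref{lem:dim} now applies with $\gamma(s)=\frac{d+2}d(d-2s)$, giving the upper bound in Theorem \ref{thm:torus}.

\subsection{The cubic equation}
Let $u$ solve $iu_t+u_{xx}+|u|^2u=0$ on $\R/2\pi\Z$ with data $f\in H^s$, $s>0$. Erdo\u{g}an and Tzirakis \cite{ET} proved that
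\[
u(\cdot,t)-e^{iPt}e^{it\partial_x^2}f\in C_tH^{s+a}_x\qquad\text{for }a<\min\{2s,1/2\},
\]
where $P$ is a real constant depending on $\|f\|_2$. For $s>5/16$ we can take $s+a>1/2$, so this difference is continuous in $(x,t)$. Thus Theorem \ref{thm:circle} holds for the cubic equation as well. Almost everywhere convergence for $s>1/3$ was obtained in \cite{CLS}.

\section{Large value estimates}\label{sec:large}
In this section we prove Theorem \ref{thm:large}.

\subsection{Decomposition}
For $Q\ge1$ and $M>0$, let $\cM(Q,M)$ be the set of $(x,t)\in\T^2$ for which there are integers $a,b,q$ satisfying
\[
Q\le q<2Q,\qquad\gcd(b,q)=1,\qquad\Big\|x-\frac aq\Big\|\le\frac1M,\qquad\Big\|t-\frac bq\Big\|\le\frac1{M^2}.
\]
The kernel
\[
K(x,t)=\sum_{n\in\Z}e^{-\pi n^2/N^2}e(nx+n^2t)
\]
is concentrated on such sets. The next lemma is a form of the classical major arc estimate (cf. \cite{Bo93}). It is proved in Appendix \ref{sec:kernel}.

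\begin{lemma}\label{lem:kernel}
For $N\ge3$,
\[
|K|\les1+N(\log N)^{1/2}\sum_{Q,L}(QL)^{-1/2}\,1_{\cM(Q,N/L)},
\]
where $Q,L\ge1$ run over the dyadic numbers with $QL\le6N\log N$.
\end{lemma}

The main step is the following count.

\begin{prop}\label{prop:count}
Let $1\le Q\le N/100$, where $N$ need not be an integer. Let $A,B\subset\T^2$ have at most $V$ points each. Suppose that, within each of these sets, the first coordinates of distinct points are $N^{-1}$-separated. Then
\begin{equation}\label{eqn:count}
\#\{(z,z')\in A\times B:z-z'\in\cM(Q,N)\}\less V^{3/2}Q^{1/2}\Big(1+\frac{Q^3}{N^2}\Big)^{1/2}.
\end{equation}
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:large}, assuming Proposition \ref{prop:count}]
We may assume that $N$ is large and that $X$ lies in an arc of length $1/2$. Since $\#X\le N$, we may also assume that $\lambda\ge N^{5/16}$. For each $x\in X$, choose $t$ with $|\bU f(x,t)|\ge\lambda$. Let $W$ be the set of these points $z=(x,t)$, and let $V=\#W$. With suitable unimodular numbers $\omega_z$, the Cauchy--Schwarz inequality gives
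\begin{equation}\label{eqn:TT}
\lambda^2V^2\le\sum_{|n|\le N}\Big|\sum_{z\in W}\omega_z\,e(nx+n^2t)\Big|^2\les\sum_{z,z'\in W}|K(z-z')|.
\end{equation}

Fix $0<\eta\le1/8$ and put $Q_0=N^{2+\eta}\lambda^{-4}\le N^{7/8}$. We insert Lemma \ref{lem:kernel} into \eqref{eqn:TT}. The constant term and the terms with $QL>Q_0$ contribute
\[
O\big(V^2+N^{-\eta/2}(\log N)^{5/2}\lambda^2V^2\big),
\]
which is absorbed by the left-hand side. Hence there are $Q,L$ with $QL\le Q_0$ such that
\begin{equation}\label{eqn:oneQ}
\lambda^2V^2\less N(QL)^{-1/2}\,\#\{(z,z')\in W^2:z-z'\in\cM(Q,N/L)\}.
\end{equation}

We claim that the number of pairs in \eqref{eqn:oneQ} is $\less(QL)^{1/2}V^{3/2}(1+Q_0^3/N^2)^{1/2}$. This is trivial if $L>V$. If $L\le V$, number the points of $X$ in order along the arc and split them according to their index modulo $L$. This divides $W$ into $L$ sets of at most $2V/L$ points, each with $L/N$-separated first coordinates. As $Q\le N^{-1/8}(N/L)$, Proposition \ref{prop:count} applies to any two of these sets, with $N/L$ in place of $N$. The number of pairs is therefore
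\[
\less L^2\Big(\frac VL\Big)^{3/2}Q^{1/2}\Big(1+\frac{Q^3L^2}{N^2}\Big)^{1/2},
\]
and the claim follows. Now \eqref{eqn:oneQ} yields
\[
V\less N^2\lambda^{-4}\big(1+Q_0^3N^{-2}\big)=N^2\lambda^{-4}+N^{6+3\eta}\lambda^{-16}.
\]
Since $\eta$ is arbitrary, this proves \eqref{eqn:large}.
\end{proof}

\subsection{Common divisors and classes}
We turn to Proposition \ref{prop:count}. Fix a small $\eta>0$, and let $N$ be large in terms of $\eta$. We may assume that $V\le N$, by the separation. We may also assume that $Q\le V$, since otherwise \eqref{eqn:count} is trivial.

We regard the pairs in \eqref{eqn:count} as the edges of a bipartite graph on $A\sqcup B$, and denote their number by $E\ge1$. Write $z=(x,t)$ and $z'=(x',t')$. Distinct fractions with denominators less than $2Q$ differ by more than $(2Q)^{-2}>2N^{-2}$. So an edge $(z,z')$ determines its fraction $b/q$ modulo $1$. We call $q$ the \emph{modulus} of the edge.

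For a vertex $v$, let $\deg(v)$ be the number of edges at $v$, and let $\deg(v,q)$ be the number of those with modulus $q$. By pigeonholing, there are dyadic numbers $D,k,D',k'$ and a set $\cE_1$ of $\gtrsim(\log N)^{-4}E$ edges such that, for every $(z,z')\in\cE_1$ with modulus $q$,
\begin{align*}
D&\le\deg(z)<2D,& k&\le\deg(z,q)<2k,\\
D'&\le\deg(z')<2D',& k'&\le\deg(z',q)<2k'.
\end{align*}
Put $J=D/k$ and $J'=D'/k'$. The hypotheses are symmetric in $A$ and $B$, so we may assume that
\begin{equation}\label{eqn:J}
J\le J'.
\end{equation}
Let $B_1$ be the set of vertices in $B$ that lie on an edge of $\cE_1$. We record three consequences of the pigeonholing.
\begin{enumerate}[(a)]
\item The edges of $\cE_1$ at a given $z\in A$ have at most $2J$ different moduli.
\item At most $2k'$ edges of $\cE_1$ at a given $z'\in B_1$ have the same modulus.
\item $\#B_1\le E/D'$.
\end{enumerate}

For $z'\in B_1$ and a positive integer $c$, let $n(z',c)$ be the number of edges of $\cE_1$ at $z'$ whose modulus is divisible by $c$. Choose $c=c(z')$ to maximize $c^\eta n(z',c)$. Then $c(z')<2Q\le N$. Let $\cE_2$ consist of the edges $(z,z')\in\cE_1$ whose modulus is divisible by $c(z')$. Comparison with $c=1$ gives
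\begin{equation}\label{eqn:E2}
\#\cE_2\ge N^{-\eta}\#\cE_1\gtrsim N^{-\eta}(\log N)^{-4}E.
\end{equation}

\begin{lemma}\label{lem:gcd}
Let $q_1$ be the modulus of an edge of $\cE_2$ at $z'\in B_1$. At least half of the edges of $\cE_2$ at $z'$ have a modulus $q_2$ with $\gcd(q_1,q_2)\le N^\eta c(z')$.
\end{lemma}

\begin{proof}
Write $c=c(z')$. By maximality, $n(z',cr)\le r^{-\eta}n(z',c)$ for every $r\ge1$. If $\gcd(q_1,q_2)=cr$, then $r\mid q_1$ and $cr\mid q_2$. So the number of edges with $r>N^\eta$ is at most $\tau(q_1)N^{-\eta^2}n(z',c)\le\frac12n(z',c)$.
\end{proof}

For each $c<2Q$, partition the circle $\R/c^{-1}\Z$ into arcs with lengths between $\frac12N^{-2}$ and $N^{-2}$. We place $z',z''\in B_1$ in the same \emph{class} if $c(z')=c(z'')=c$ and $t',t''$ lie in the same arc of $\R/c^{-1}\Z$. The classes form a partition of $B_1$.

\begin{lemma}\label{lem:same}
All the edges of $\cE_2$ from a given $z\in A$ to a given class have the same modulus.
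\end{lemma}

\begin{proof}
Let $b'/q'$ and $b''/q''$ be the fractions of two such edges, and let $c$ be the divisor attached to the class. For some integer $j$,
\[
\Big\|\frac{b''}{q''}-\frac{b'}{q'}-\frac jc\Big\|\le3N^{-2}.
\]
Since $c\mid q'$, the left-hand side is a multiple of $1/(q'q'')>3N^{-2}$. So it vanishes. As $b''/q''$ is in lowest terms, $q''\mid q'$. By symmetry, $q'=q''$.
\end{proof}

\subsection{An application of the large sieve}
Let $\delta=2Q/N$. Fix a trigonometric polynomial $\varphi\ge0$ of degree at most $1/\delta$ such that
\[
\varphi(\theta)\ge1\quad\text{for }\|\theta\|\le3\delta,\qquad|\widehat\varphi(h)|\le C_0\delta\quad\text{for all }h,
\]
where $C_0$ is an absolute constant. A multiple of the Fej\'er kernel of order $\lfloor1/(6\delta)\rfloor$ has these properties. Set
\[
m_0=N^{3\eta}Q/J'.
\]
Consider an edge $(z,z')\in\cE_2$. Let $C$ be the class of $z'$, and let $m$ be the number of edges of $\cE_2$ from $z$ to $C$. We call the edge
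\begin{itemize}
\item \emph{light} if $m\le m_0$,
\item \emph{diffuse} if $m_0<m\le2C_0\delta\,\#C$,
\item \emph{heavy} otherwise.
\end{itemize}
Summing over $z$ and $C$, we see that the number of diffuse edges is at most
\begin{equation}\label{eqn:diffuse}
2C_0\delta V^2\les QV\le V^{3/2}Q^{1/2}.
\end{equation}

\begin{lemma}\label{lem:heavy}
The number of heavy edges is $O(N^{-2\eta}E)$.
\end{lemma}

\begin{proof}
Fix a class $C$, and let $Y$ be the set of first coordinates of its points. Thus $Y$ is $N^{-1}$-separated and $\#Y=\#C$. For each $q\in[Q,2Q)$, let $Y_q\subset Y$ correspond to the points of $C$ that lie on a heavy edge with modulus $q$. Define
\[
\Phi_q(\theta)=\sum_{y\in Y}\varphi(\theta-qy),\qquad S(l)=\sum_{y\in Y}e(ly).
\]
The mean of $\Phi_q$ is $\mu=\widehat\varphi(0)\,\#C\le C_0\delta\,\#C$.

Suppose that $(z,z')$ is a heavy edge with modulus $q$ and $z'\in C$. By Lemma \ref{lem:same}, all the $m$ edges of $\cE_2$ from $z$ to $C$ have modulus $q$. So there are $m$ points $y\in Y$, including $x'$, with $\|qy-qx\|\le\delta$. Consequently $\Phi_q(\theta)\ge m$ whenever $\|\theta-qx'\|\le\delta$. This shows that
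\[
\Phi_q>\max\{m_0,2\mu\}\quad\text{on }\ \Omega_q=\bigcup_{y\in Y_q}\{\theta:\|\theta-qy\|\le\delta\}.
\]
Since $\varphi\ge1$ on $[-\delta,\delta]$, it follows that
\[
2\delta\,\#Y_q\le\int_{\Omega_q}\Phi_q\le\frac1{m_0}\int_{\Omega_q}\Phi_q^2\le\frac4{m_0}\int_\T(\Phi_q-\mu)^2\les\frac{\delta^2}{m_0}\sum_{0<|h|\le1/\delta}|S(hq)|^2.
\]
Here $0<|hq|\le N$, and each such integer arises from at most $N^\eta$ pairs $(h,q)$. We sum over $q$ and use the large sieve to get
\[
\sum_q\#Y_q\les\frac{\delta N^\eta}{m_0}\sum_{|l|\le N}|S(l)|^2\les\frac{N^\eta Q}{m_0}\,\#C .
\]
Finally, we sum over the classes. By (b) and (c), the number of heavy edges is
\[
\les k'\,\frac{N^\eta Q}{m_0}\,\#B_1\le\frac{N^\eta Q}{J'm_0}\,E=N^{-2\eta}E.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{prop:count}}
By Lemma \ref{lem:heavy} and \eqref{eqn:E2}, at most one third of the edges of $\cE_2$ are heavy. If at least one third are diffuse, then \eqref{eqn:E2} and \eqref{eqn:diffuse} give $E\les N^{2\eta}V^{3/2}Q^{1/2}$, which suffices. We may therefore assume that the set $\cE_3$ of light edges satisfies $\#\cE_3\ge\frac13\#\cE_2$.

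Let $P$ be the number of triples $(z_1,z_2,z')\in A\times A\times B_1$ such that $(z_1,z')\in\cE_3$, $(z_2,z')\in\cE_2$, and the moduli $q_1,q_2$ of these two edges satisfy $\gcd(q_1,q_2)\le N^\eta c(z')$. Lemma \ref{lem:gcd} and the Cauchy--Schwarz inequality give
\begin{equation}\label{eqn:Plower}
P\ge\frac12\sum_{z'\in B_1}\big(\#\{z:(z,z')\in\cE_3\}\big)^2\ge\frac{(\#\cE_3)^2}{2V}.
\end{equation}

For an upper bound, fix $z_1=(x_1,t_1)$ and $z_2=(x_2,t_2)$. We count the possible $z'$ in four steps.

\smallskip
\emph{Step 1.} By (a), there are at most $2J$ choices for $q_1$. The numbers $c=c(z')$ and $g=\gcd(q_1,q_2)$ both divide $q_1$, so there are at most $\tau(q_1)^2\le N^\eta$ choices for them. Fix $q_1,c,g$, and recall that $c\mid g$ and $g/c\le N^\eta$.

\smallskip
\emph{Step 2.} Let $b_i/q_i$ be the fraction of the edge $(z_i,z')$, and write $q_i=gr_i$. Subtracting the approximations to $t_1-t'$ and $t_2-t'$ gives
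\[
\Big\|t_1-t_2-\frac{b_1}{q_1}+\frac{b_2}{q_2}\Big\|\le\frac2{N^2}.
\]
We multiply by $q_1$ and obtain
\begin{equation}\label{eqn:farey}
\Big\|q_1(t_1-t_2)+\frac{b_2r_1}{r_2}\Big\|\le\frac{4Q}{N^2}.
\end{equation}
The denominator $r_2$ is less than $2Q$, and such fractions are $(2Q)^{-2}$-separated. So there are at most $1+32Q^3/N^2$ choices for $b_2r_1/r_2$ modulo $1$. Fix one of them.

\smallskip
\emph{Step 3.} Both $b_2$ and $r_1$ are coprime to $r_2$, and $r_1=q_1/g$ is known. Hence the fraction chosen in Step 2 determines $r_2$ and the residue of $b_2$ modulo $r_2$. It therefore determines $b_2/q_2$ modulo $g^{-1}\Z$. Since $\|t_2-t'-b_2/q_2\|\le N^{-2}$, the point $t'$ is within $N^{-2}$ of a known coset of $g^{-1}\Z$. This coset is a union of $g/c$ cosets of $c^{-1}\Z$. Thus $z'$ belongs to one of $O(N^\eta)$ known classes.

\smallskip
\emph{Step 4.} There are at most $m_0$ light edges from $z_1$ to any one class.

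\smallskip
We multiply these bounds, sum over $z_1$ and $z_2$, and use \eqref{eqn:J}. This yields
\[
P\les V^2N^{2\eta}Jm_0\Big(1+\frac{Q^3}{N^2}\Big)\le N^{5\eta}V^2Q\Big(1+\frac{Q^3}{N^2}\Big).
\]
Together with \eqref{eqn:Plower} and \eqref{eqn:E2}, we get $E\les N^{4\eta}V^{3/2}Q^{1/2}(1+Q^3/N^2)^{1/2}$. This completes the proof of Proposition \ref{prop:count}, and hence of Theorem \ref{thm:large}. \qed

\begin{remark}
The factor $1+Q^3/N^2$ enters only through the number of solutions of \eqref{eqn:farey}. If \eqref{eqn:count} held without this factor, the same deduction would give almost everywhere convergence for all $s>1/4$. We do not know whether it can be removed.
\end{remark}

\section{Examples for lower bounds}\label{sec:lower}
Let $\sigma_1=2$, and let $\sigma_d=\frac{d+2}d$ for $d\ge2$. The remaining assertions of Theorems \ref{thm:circle} and \ref{thm:torus} follow from the next proposition. For $d=1$ it is essentially contained in \cite{EL}; the proof below covers all dimensions at once.

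\begin{prop}\label{prop:lower}
Let $0<s<d/2$. Suppose that $d-2s<\alpha\le d$ and $\alpha<\sigma_d(d-2s)$. Then there are $f\in H^s(\T^d)$ and a set $F$ with $\cH^\alpha(F)>0$ such that the following holds. For each $x\in F$, there is a sequence of times $t\to0$ along which $\bU f(x,t)$ is defined and unbounded. If $\alpha=d$, then $F$ has full measure.
\end{prop}

Indeed, $\alpha$ can be taken arbitrarily close to $\min\{d,\sigma_d(d-2s)\}$. For $d\ge2$, the value $\alpha=d$ is allowed exactly when $s<\frac d{d+2}$.

\subsection{A lattice of frequencies}
Let $p\equiv1\bmod4$ be a prime, and write $p=\varpi\overline\varpi$ in $\Z[i]$. We identify $\Z[i]$ with $\Z^2$, put $\kappa=\lfloor d/2\rfloor$, and define
\[
\Lambda=(\varpi^2\Z[i])^{\kappa}\times(p\Z)^{d-2\kappa}\subset\Z^d.
\]
This lattice is a rotation of $p\Z^d$. In particular, $p^2$ divides $|m|^2$ for every $m\in\Lambda$. Let $\Lambda^*\supset\Z^d$ be its dual lattice.

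Given $v\in\Z^d$ and $N\ge Cp$ with $C$ large, let $g$ be the function with $\|g\|_2=1$ whose Fourier transform is a positive multiple of the indicator of
\[
\{n\in v+\Lambda:N/2<|n|\le N\}.
\]
This set has $\sim(N/p)^d$ elements. Suppose that $t=k/p^2$ with $k\in\Z$, and that $x=\gamma-2tv+y$ with $\gamma\in\Lambda^*$. For $n=v+m$ with $m\in\Lambda$, we have
\[
n\cdot x+|n|^2t=(v\cdot\gamma-|v|^2t)+(m\cdot\gamma+|m|^2t)+n\cdot y .
\]
The first bracket does not depend on $n$, and the second is an integer. Hence
\begin{equation}\label{eqn:peak}
|\bU g(x,k/p^2)|\gtrsim(N/p)^{d/2}\qquad\text{if }\ \Big|x-\gamma+\frac{2kv}{p^2}\Big|\le\frac1{10N}.
\end{equation}
We now choose $v$ so that these peaks are spread over the whole torus.

\begin{lemma}\label{lem:cover}
Let $1<\sigma<\sigma_d$. There is $\eps>0$ such that, for every large prime $p\equiv1\bmod4$, one can choose $v\in\Z^d$ with the following property. Every $x\in\R^d$ is within $p^{-\sigma}$ of a point
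\begin{equation}\label{eqn:centers}
\gamma-2kv/p^2,\qquad\gamma\in\Lambda^*,\quad1\le k\le p^{2-\eps}.
\end{equation}
\end{lemma}

\begin{proof}
For $d=1$, take $v=1$ and $\eps=1$. The points \eqref{eqn:centers} then include all the multiples of $p^{-2}$.

Let $d\ge2$. By increasing $\sigma$, we may assume that $\sigma=1+\frac2d-\eps$ with $0<\eps<1/6$. Consider the lattice in $\R^{d+1}$ given by
\[
\cL=\{(\gamma-2kv/p^2,\ k/p^2):\gamma\in\Lambda^*,\ k\in\Z\}.
\]
Its dual is
\[
\cL^*=\{(m,l)\in\Lambda\times\Z:l\equiv2m\cdot v\bmod p^2\}.
\]
We need $\cL$ to meet every translate of $\{|x|\le p^{-\sigma}\}\times(0,p^{-\eps}]$. By the transference theorem \cite{Ba}, the covering radius of a lattice times the length of a shortest nonzero dual vector is bounded by a dimensional constant. After rescaling the coordinates, it therefore suffices that $\cL^*$ has no nonzero point with
\begin{equation}\label{eqn:dualbox}
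|m|\le Cp^\sigma,\qquad|l|\le Cp^\eps,
\end{equation}
where $C$ depends only on $d$. For large $p$, these bounds imply $|m|<p^2$ and $|l|<p$. In particular, $m=0$ forces $l=0$.

Choose $v$ uniformly at random modulo $p^2$. If $m\notin p\Z^d$, then $2m\cdot v$ is uniform modulo $p^2$. So $m$ gives a point in \eqref{eqn:dualbox} with probability $O(p^{\eps-2})$. There are $O(p^{d(\sigma-1)})=O(p^{2-d\eps})$ such $m\in\Lambda$, and their total contribution is $o(1)$.

If $0\ne m\in p\Z^d$, then $2m\cdot v$ is uniform among the multiples of $p$ modulo $p^2$. The probability is now $1/p$. Since $\varpi$ and $\overline\varpi$ are coprime,
\[
\Lambda\cap p\Z^d=(p\varpi\Z[i])^\kappa\times(p\Z)^{d-2\kappa}.
\]
So the number of these $m$ is $\les(1+p^{\sigma-3/2})^{2\kappa}p^{(\sigma-1)(d-2\kappa)}$. This is $O(p^{1-\eps})$ for $d=2,3$ and $O(p^{1/2})$ for $d\ge4$. Their total contribution is again $o(1)$, so a suitable $v$ exists.
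\end{proof}

\subsection{Proof of Proposition \ref{prop:lower}}
Choose $1<\sigma<\sigma_d$ and $s<s_1<s_2$ with $\alpha<\sigma(d-2s_2)$. For a large prime $p\equiv1\bmod4$, take $v$ from Lemma \ref{lem:cover}. Let $N$ be the largest power of $2$ with $(10N)^{\alpha/d}\le p^\sigma$. Then $N\sim p^{\sigma d/\alpha}$, so $N/p\to\infty$ as $p\to\infty$, and
\[
(N/p)^{d/2}\sim N^{(d-\alpha/\sigma)/2}\ge N^{s_2}.
\]
Take a sequence of such primes $p_j$, with corresponding $N_j$ and $g_j$, which grows so quickly that
\[
2^j+p_{j-1}^2+N_{j-1}^d\le\log N_j .
\]
Define
\[
f=\sum_jN_j^{-s_1}g_j\in H^s(\T^d),\qquad u_j=N_j^{-s_1}\bU g_j .
\]
The spectra of the $g_j$ lie in distinct dyadic shells. Thus $\bU f=\sum_ju_j$ wherever this series converges.

Let $F_j\subset\T^d$ be the union of the balls of radius $1/(10N_j)$ about the points \eqref{eqn:centers} with $p=p_j$, and let $F_\infty=\limsup F_j$. By Lemma \ref{lem:cover}, the concentric balls of radius $(10N_j)^{-\alpha/d}$ cover $\T^d$ for each $j$. If $\alpha=d$, this means that $F_\infty=\T^d$. For $\alpha<d$ we use the mass transference principle \cite{BV}: if $r_i\to0$ and $\limsup B(x_i,r_i^{\alpha/d})$ has full Lebesgue measure, then $\limsup B(x_i,r_i)$ has positive $\cH^\alpha$ measure. In both cases $\cH^\alpha(F_\infty)>0$.

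Next we remove the points where the later terms of the series interfere. Let
\[
T_i=\{k/p_j^2:j<i,\ 1\le k\le p_j^2\},\qquad Z_i=\Big\{x:\max_{t\in T_i}|u_i(x,t)|>2^{-i}\Big\}.
\]
We apply the large sieve to $u_i(\cdot,t)$ for each $t\in T_i$. It shows that $Z_i$ is covered by
\[
O\big(\#T_i\cdot4^iN_i^{d-2s_1}\big)=O\big(N_i^{d-2s}\big)
\]
balls of radius $1/N_i$. Since $\alpha>d-2s$, the set $Z=\limsup Z_i$ satisfies $\cH^\alpha(Z)=0$.

Put $F=F_\infty\setminus Z$, and let $x\in F$. By \eqref{eqn:peak}, for infinitely many $j$ there is a time $t_j=k/p_j^2\in(0,p_j^{-\eps}]$ with
\[
|u_j(x,t_j)|\gtrsim N_j^{s_2-s_1}.
\]
The earlier terms satisfy $\sum_{i<j}\|u_i\|_\infty\les jN_{j-1}^{d/2}\le(\log N_j)^2$. Since $x\notin Z$ and $t_j\in T_i$ for $i>j$, the later terms satisfy $\sum_{i>j}|u_i(x,t_j)|\le1$ when $j$ is large. Therefore $\bU f(x,t_j)$ is defined, and $|\bU f(x,t_j)|\to\infty$ along these $j$. \qed

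\appendix
\section{Proof of Lemma \ref{lem:kernel}}\label{sec:kernel}
By Dirichlet's theorem, we can write $t=b/q+\beta$ with $1\le q\le N$, $\gcd(b,q)=1$ and $|\beta|\le1/(qN)$. Poisson summation on each residue class modulo $q$ gives
\[
K(x,t)=\frac1q\sum_{a\in\Z}G(a)\,I(x-a/q),
\]
where
\[
G(a)=\sum_{n\bmod q}e\Big(\frac{bn^2+an}q\Big),\qquad I(y)=\int_\R e^{-\pi\xi^2/N^2}e(y\xi+\beta\xi^2)\,d\xi .
\]
The Gauss sum satisfies $|G(a)|\le(2q)^{1/2}$. Let $r=(1+4N^4\beta^2)^{1/2}$. Evaluating the Gaussian integral, we find that
\[
|I(y)|=Nr^{-1/2}e^{-\pi N^2y^2/r^2}.
\]
Since $r\le3N/q$, the width $r/N$ of this Gaussian is at most three times the spacing of the points $a/q$. If $\rho$ denotes the distance from $x$ to $q^{-1}\Z$, it follows that
\[
|K(x,t)|\les N(qr)^{-1/2}e^{-\pi N^2\rho^2/(2r^2)}.
\]
Choose dyadic $Q,L$ with $Q\le q<2Q$ and $r\log N\le L<2r\log N$. Then $QL\le6N\log N$ and $|\beta|\le r/N^2\le(L/N)^2$. If $\rho\le L/N$, then $(x,t)\in\cM(Q,N/L)$ and
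\[
|K(x,t)|\les N(\log N)^{1/2}(QL)^{-1/2}.
\]
If $\rho>L/N$, then $|K(x,t)|\les Ne^{-(\log N)^2}\les1$. \qed

\end{document}
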